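# Hyperbolic Topological Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** A manifold has large waist if every map from it to a lower-dimensional Euclidean space has a large fiber. For real hyperbolic manifolds, spectral methods give waist bounds linear in the volume, but only in codimension one. For every $n\ge2$, we construct closed arithmetic hyperbolic $n$-manifolds $M_i$ of unbounded volume such that every continuous map $M_i\to\mathbb R^q$, $1\le q\le n-1$, has a fiber of $(n-q)$-dimensional Hausdorff measure at least $c\operatorname{Vol}(M_i)$. For $n\ge4q+2$, we also construct such manifolds for which some fiber always has first Betti number at least $c\operatorname{Vol}(M_i)$.

## 1 Introduction

Expansion connects combinatorics with Riemannian geometry. Every continuous map from an expander graph to the line has a fiber meeting a fixed fraction of the edges. Congruence covers of a closed arithmetic hyperbolic manifold behave in the same way: their Cheeger constants are bounded below, so every function has a level set of area comparable to the volume. Gromov (2009, 2010) asked for analogues in which the target is $\mathbb R^q$, or in which fibers are measured by their homology. Arithmetic hyperbolic manifolds are a basic test case for these questions (Gromov and Guth, 2012; Guth, 2014).

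We consider the existence problem. Are there closed hyperbolic manifolds of unbounded volume for which every map to $\mathbb R^q$ has a fiber whose size, or whose homology, is proportional to that volume?

For simplicial complexes of bounded degree, the corresponding overlap problem was solved by Kaufman, Kazhdan and Lubotzky (2016) and Evra and Kaufman (2024), using quotients of buildings. For manifolds, Bader and Sauer (2024) proved codimension-two waist inequalities under Kazhdan's property (T), and Frączyk and Lowe (2024) treated octonionic hyperbolic manifolds. Zung (2024) constructed 3-manifolds with large width over $\mathbb R^2$. Linear bounds on the Betti numbers of fibers are known for functions on expanding hyperbolic 3-manifolds (Gromov, 2009; see also Lackenby, 2006).

Real hyperbolic lattices do not have property (T), and every homomorphism into them from a Kazhdan group has finite image. Hence these higher expanders cannot simply be placed inside hyperbolic manifolds. To our knowledge, no real hyperbolic family was known to have linear waist for any $q\ge2$.

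**Illustrative example.** Take $n=3$ and $q=2$. The cyclic covers of a fibered hyperbolic 3-manifold map to the plane with fibers of bounded length. We obtain hyperbolic 3-manifolds at the opposite extreme, for which every continuous map to the plane has a fiber of length at least $c\operatorname{Vol}$.

**Contributions.** We solve the existence problem for fiber size in every dimension $n$ and every codimension $q<n$ (Theorem 5.1). We solve it for fiber homology whenever $n\ge4q+2$ (Theorem 5.2). Both proofs transport expansion by chain maps. We show that the hyperbolization of any cube complex immersed in the $n$-torus is, on fundamental groups, a retract of a closed hyperbolic $n$-manifold. We then show that an $(n-1)$-dimensional expander admits a suitable chain map into such a complex. A localized cup product gives the bound on Betti numbers.

## 2 Preliminaries: Expansion Tools for Waist Inequalities

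This section collects the inputs and two lemmas. All proofs appear in the Appendix.

**Chains and grids.** Coefficients are real. For a cellular chain or cochain $u$, let $|u|$ be the number of cells in its support. We adjust degree-dependent signs in cap products without comment.

A *grid* is a cube $Q\subset\mathbb R^q$ divided into cubes of side $\varepsilon$. We use the supremum norm on $\mathbb R^q$ and identify each cell $t$ of $Q$ with its dual cochain. The acyclic carrier theorem gives an augmentation-preserving chain map $\mathsf a$ from singular to cellular chains of $Q$ that carries each simplex into the smallest grid box containing it. Hence:

$$
\text{if }\sigma\subset V,\ \operatorname{diam}V<\varepsilon,\text{ and }t\text{ occurs in }\mathsf a(\sigma),\text{ then }V\subset B(y,4\varepsilon)\text{ for all }y\in t. \tag{1}
$$

**Cosystolic expanders.** Fix $d\ge1$. Consider the building of $\mathrm{PGL}_r(\mathbb Q_p)$, with $r$ and then $p$ sufficiently large. Choose a torsion-free cocompact lattice with simplicial quotient, and normal subgroups of indices $D_i\to\infty$. The $d$-skeleta of the quotients form connected covers $X_i\to X$ of degree $D_i$. They have the following properties.

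- **(A1)** The link of each simplex $\sigma$ of $X$ has reduced cohomology only in degree $d-\dim\sigma-1$.
- **(A2)** There are $L\ge1$ and $\eta>0$, independent of $i$, such that the following holds for $0\le j\le d$. Let $z$ be a $j$-cocycle of $X_i$, assumed to be a coboundary if $j=d$. If $|z|<\eta D_i$, then $z=\delta u$ with $|u|\le L|z|$. For $j=0$ this means $z=0$.

Property (A1) follows from the Solomon–Tits theorem. Property (A2) is cosystolic expansion, due to Evra and Kaufman (2024) over $\mathbb F_2$ and to Kaufman and Mass (2021) over arbitrary abelian groups; see also Dikstein and Dinur (2024). Their local-to-global criterion applies because the proper links are spherical buildings, and its spectral hypothesis follows from Oppenheim (2018).

The first lemma is a form of the filling argument of Gromov (2010), as presented by Dotterrer, Kaufman and Wagner (2018).

**Lemma 2.1 (Filling).** *There is $\kappa>0$ with the following property. Let $Q\subset\mathbb R^q$ be a grid, $1\le q\le d$, and let $G:C^*(Q)\to C^*(X_i)$ be a cochain map with $G(1)\ne0$. Then $|G(t)|\ge\kappa D_i$ for some cell $t$.*

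**Hausdorff content.** Let $\|S\|_k$ be the infimum of $\sum_j r_j^k$ over covers of $S$ by open sets of diameters $r_j\le1$. It is nonincreasing in $k$, and is at most a constant times the Hausdorff measure $\mathcal H^k(S)$. The content of a singular chain is that of its support.

The second lemma is the deformation theorem of Federer and Fleming (1960) with content in place of mass; compare Guth (2017).

**Lemma 2.2 (Deformation).** *Let $M_0$ be a smoothly triangulated closed Riemannian $n$-manifold, and let $1\le k\le n$. In any finite cover of $M_0$, a singular $k$-chain $T$ with simplicial boundary can be written $T=P+\partial R$, where $P$ is simplicial and*
$$|P|+\|R\|_{k+1}\le C(\|T\|_k+1).$$
*The constant $C$ depends only on $M_0$ and its triangulation.*

## 3 Framework

For a compact polyhedron $Y$, define the *cohomological width*
$$
b_q(Y)=\min_{F:Y\to\mathbb R^q}\ \max_y\ \operatorname{rank}\big[H^1(Y)\to\check H^1(F^{-1}(y))\big].
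$$
For a closed Riemannian $n$-manifold $Y$, define the *waist*
$$
w_q(Y)=\inf_{F:Y\to\mathbb R^q}\ \sup_y\ \|F^{-1}(y)\|_{n-q}.
$$
In both definitions $F$ ranges over all continuous maps.

Our manifolds will cover a standard arithmetic manifold. Let $\phi=(1+\sqrt5)/2$ and $\mathcal O=\mathbb Z[\phi]$, and put
$$\langle x,y\rangle=-\phi x_0y_0+x_1y_1+\dots+x_ny_n .$$
The Galois conjugate of this form is positive definite, so its special orthogonal group over $\mathcal O$ is a cocompact lattice. Let $\Gamma(m)$ be the principal congruence subgroup of level $m$. A *wall of color* $j\in\{1,\dots,n\}$ is a hyperplane $v^\perp\subset\mathbb H^n$ with $v\in\Gamma(m)e_j$.

**Lemma 3.1.** *For every $R_0\ge2$ there is $m$ such that $\Gamma(m)$ is torsion-free and lies in $\mathrm{SO}_0(n,1)$, each wall determines its color and its normal $v$, and the following hold.*

- **(C1)** *Two distinct walls are either more than $R_0$ apart, or orthogonal and of different colors.*
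- **(C2)** *The points lying on $n$ walls form a single $\Gamma(m)$-orbit.*

Such arrangements go back to Millson and Raghunathan (1981) and Charney and Davis (1995). We fix $R_0$ large enough for Lemma 4.1 below. By Bergeron, Haglund and Wise (2011), building on Haglund and Wise (2008), there is a subgroup $\Gamma\le\Gamma(m)$ of finite index $e$ with the following property.

- **(C3)** Every quasiconvex subgroup of $\Gamma$ is a retract of a finite-index subgroup of $\Gamma$.

Set $M=\Gamma\backslash\mathbb H^n$.

## 4 Construction

The walls of color $j$ are disjoint and co-oriented. Give their complementary regions integer levels that increase by one at each positive crossing. Within distance $1/2$ of a wall, let $\theta_j$ be the signed distance to the wall plus the level of its positive side. Elsewhere, let $\theta_j$ be the level plus $1/2$. This defines a continuous function that is an integer exactly on the walls of color $j$.

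The group $\Gamma(m)$ changes each $\theta_j$ by integer constants, so we obtain a map
$$\theta:M\to\mathbb T^n=\mathbb R^n/\mathbb Z^n .$$
By (C2), $\theta^{-1}(0)$ consists of $e$ regular points of the same sign. We orient $M$ so that this sign is positive.

Let $W$ be a finite cube complex. A *cubical immersion* $\iota:W\to\mathbb T^n$ is a locally injective map that lifts, on each cube, to an isometry onto a cell of the unit grid in $\mathbb R^n$. Following Charney and Davis, define the *hyperbolization*
$$Z(W)=\{(w,x)\in W\times M:\iota(w)=\theta(x)\}.$$
For a cube $c$, the space $Z(c)$ is a compact oriented manifold with corners, of the same dimension as $c$, with boundary $Z(\partial c)$. Triangulate $Z(W)$ so that these pieces are subcomplexes. Then
$$\mathsf t:C_*(W)\to C_*(Z(W)),\qquad \mathsf t(c)=[Z(c)],\tag{2}$$
is a chain map that multiplies the augmentation by $e$. It lifts to every cover of $W$.

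A *face* of $\mathbb H^n$ is the closure of a nonempty set obtained by prescribing, for each wall, either the wall itself or one of its open sides.

**Lemma 4.1.** *Suppose that $R_0$ is sufficiently large in terms of $n$. Let $Y$ be a connected polyhedral complex with a locally injective map to $\mathbb H^n$ that sends each cell isometrically onto a face. Then this map is injective and its image is quasiconvex.*

No curvature condition on the links of $Y$ is needed. Together with (C3), the lemma places covers of $Z(W)$ in closed hyperbolic manifolds of comparable size.

**Proposition 4.2.** *Let $W\to\mathbb T^n$ be a cubical immersion. Let $Z_i\to Z(W)$ be covers of degree $D_i$, and let $Z_i'$ be a component of $Z_i$. After passing to a subsequence, there are a finite cover $M_0\to M$, connected covers $M_i\to M_0$ of degree at most $D_i$, and maps $f_i:Z_i'\to M_i$ such that:*

1. *The map $f_i^*:H^1(M_i)\to H^1(Z_i')$ is onto.*
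2. *For triangulations lifted from $M_0$ and from a fixed subdivision of $Z(W)$, the map $f_i$ is simplicial. The number of simplices mapped onto any given simplex is bounded independently of $i$.*

A $d$-complex need not immerse in $\mathbb R^{d+1}$. The next result provides a substitute on the level of chains. Write $\pi=\pi_1(X)$. For a space mapping to $X$, a tilde denotes the pullback of the universal cover of $X$.

**Proposition 4.3.** *Let $n=d+1$ and assume (A1). There are a finite cube complex $W$, a cubical immersion $W\to\mathbb T^n$, a map $W\to X$, and a $\pi$-equivariant, augmentation-preserving chain map $C_*(\widetilde X)\to C_*(\widetilde W)$.*

## 5 Lower Bounds

Our first main result treats all codimensions with one sequence of manifolds.

**Theorem 5.1.** *For every $n\ge2$ there are $c>0$, a closed arithmetic hyperbolic $n$-manifold $M_0$, and connected finite covers $M_i\to M_0$ with $\operatorname{Vol}(M_i)\to\infty$, such that*
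$$w_q(M_i)\ge c\operatorname{Vol}(M_i)\qquad\text{for all }1\le q\le n-1 .$$
*In particular, after decreasing $c$, every continuous map $F:M_i\to\mathbb R^q$ has a fiber with*
$$\mathcal H^{n-q}(F^{-1}(y))\ge c\operatorname{Vol}(M_i).$$

The order of growth is optimal among covers of a fixed manifold. Indeed, composing $M_i\to M_0$ with one generic piecewise linear map gives fibers of measure $O(\operatorname{Vol}M_i)$.

A large fiber may still have little homology. The second main result rules this out.

**Theorem 5.2.** *For every $q\ge1$ and $n\ge4q+2$ there are $c>0$, a closed arithmetic hyperbolic $n$-manifold $M_0$, and connected finite covers $M_i\to M_0$ with $\operatorname{Vol}(M_i)\to\infty$, such that*
$$b_q(M_i)\ge c\operatorname{Vol}(M_i).$$
*In particular, every continuous map $M_i\to\mathbb R^q$ has a fiber whose first Čech Betti number is at least $c\operatorname{Vol}(M_i)$.*

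Since $\dim H^1(M_i)=O(\operatorname{Vol}M_i)$, a single fiber detects a fixed fraction of the first cohomology of $M_i$. The proof localizes the Lusternik–Schnirelmann argument that Gromov (2010) used for maps from tori.

## 6 Discussion

Linear waist occurs among closed real hyperbolic $n$-manifolds in every codimension below $n$, although their fundamental groups lack property (T).

The construction has limits. The covers are specially chosen, so it does not decide whether *congruence* covers have linear waist. We also do not obtain injectivity radii tending to infinity. Finally, we do not expect the condition $n\ge4q+2$ in Theorem 5.2 to be optimal.

# Appendix

## A Proofs

**Notation.** The letters $C,c,\Delta$ denote positive constants that do not depend on the cover, the map $F$, or the grid in its target.

### A.1 Proof of Lemma 2.1

Let $\mu=\max_t|G(t)|$, and suppose that $(1+2qL)^q\mu<\eta D_i$. We construct a linear map $h$ of degree $-1$ with $G=\delta h+h\delta$, by downward induction on $j=\dim t$.

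If $j=q$, then $t$ is a coboundary in $Q$, and so $G(t)$ is a coboundary. For $j<q$, the induction hypothesis shows that
$$z_t=G(t)-h(\delta t)$$
is a cocycle. Since $\delta t$ involves at most $2q$ cells, induction also gives $|z_t|\le(1+2qL)^{q-j}\mu$. In either case (A2) supplies $h(t)$ with $\delta h(t)=z_t$ and $|h(t)|\le L|z_t|$.

In degree zero we obtain $G=h\delta$, so $G(1)=0$, a contradiction. Thus $\kappa=\eta(1+2dL)^{-d}$ works. ∎

### A.2 Proof of Lemma 2.2

Up to a fixed bi-Lipschitz change, all simplices are regular with unit edges. Cover the support of $T$ by finitely many sets $E_j$ of diameters at most $r_j\in(0,1]$, with total *weight* $\sum r_j^k\le C(\|T\|_k+1)$.

We deform $T$ in stages $l=n,n-1,\dots,k$, while building a subcomplex $B$ that is initially empty. Before stage $l$, the chain lies in the union of $B$ and the $l$-skeleton.

For an $l$-simplex $\sigma\not\subset B$, let $w_\sigma$ be the weight of the sets meeting $\sigma$. Each set meets boundedly many simplices, so $\sum_\sigma w_\sigma$ is at most $C$ times the total weight. Fix a small constant $c_0$. If $w_\sigma\ge c_0$, add $\sigma$ to $B$.

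Otherwise, consider the points $a$ of the concentric half-size simplex such that $\operatorname{dist}(a,E_j\cap\sigma)\ge r_j$ for every $E_j$ meeting $\sigma$. Since $r_j^l\le r_j^k$, these points fill at least half of that simplex. Push the chain radially from such a point $a$ to $\partial\sigma$.

The image of $E_j\cap\sigma$ has diameter at most $\rho_j=Cr_j/\operatorname{dist}(a,E_j\cap\sigma)$. Its track lies within $\rho_j$ of a segment, so the track has $(k+1)$-content at most $C\rho_j^k$. There are two cases.

- If $l>k$, the function $|a|^{-k}$ is locally integrable on $\mathbb R^l$. Averaging gives a point $a$ with $\sum\rho_j^k\le Cw_\sigma$. We add the images of the sets $E_j\cap\sigma$ to the cover. Over the whole stage, this multiplies the total weight by at most $C$.
- If $l=k$, the tracks lie in the $k$-skeleton and have zero $(k+1)$-content.

All these homotopies fix the $(k-1)$-skeleton, and hence fix $\partial T$. The final chain lies in the union of $B$ and the $(k-1)$-skeleton. Within that subcomplex it is homologous to a simplicial chain $P$, whose simplices belong to $B$.

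The complex $B$ has at most $C(\|T\|_k+1)$ simplices. The resulting chain $R$ lies in the union of $B$, the tracks and the $(k-1)$-skeleton. Both estimates follow. ∎

### A.3 Proof of Lemma 3.1

The group $\Gamma(1)$ is finitely generated. Its spinor norms therefore form a finite set of square classes of $\mathbb Q(\sqrt5)$. Each nontrivial class remains nontrivial at some finite place, and the spinor norm is locally constant at that place. Hence $\Gamma(m)$ has trivial spinor norm when $m$ is sufficiently divisible, and so lies in $\mathrm{SO}_0(n,1)$. It is torsion-free for $m\ge3$. We also require $m^2/2-1>\cosh R_0$.

Let $v\in\Gamma(m)e_j$ and $w\in\Gamma(m)e_k$. Then $a=\langle v,w\rangle-\delta_{jk}$ belongs to $m\mathcal O$. The Cauchy–Schwarz inequality for the conjugate form bounds the conjugate of $a$ by $2$ in absolute value. There are three cases.

- If $a\ne0$, taking the norm gives $|a|\ge m^2/2$. Thus $|\langle v,w\rangle|>\cosh R_0$, and the walls are more than $R_0$ apart.
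- If $a=0$ and $j=k$, equality in Cauchy–Schwarz gives $v=w$.
- If $a=0$ and $j\ne k$, the walls are orthogonal.

This proves (C1), and shows that colors and normals are well defined.

Now let $n$ walls meet at a point. Their normals $v_1,\dots,v_n$ are orthonormal, and $v_j\equiv e_j\pmod m$. Let $g$ be the real isometry of the form with determinant one and $ge_j=v_j$ for $j\ge1$. The vector $v_0=ge_0$ satisfies
$$\langle v_0,x\rangle=-\phi\det(x,v_1,\dots,v_n)\qquad\text{for all }x .$$
Since $\phi$ is a unit, $v_0$ is integral and $v_0\equiv e_0\pmod m$. Thus $g\in\Gamma(m)$, which proves (C2). ∎

### A.4 Proof of Lemma 4.1

Put $r_0=R_0/(1+\sqrt n)$. We begin with a claim about faces.

*Claim.* For $x\in\mathbb H^n$ and $0\le r\le r_0$, there is a point $p$ with $d(x,p)\le\sqrt n\,r$ that belongs to every face meeting the closed ball $\bar B(x,r)$.

By (C1), the walls meeting the ball are pairwise orthogonal. Let $v_1,\dots,v_s$ be their normals, and let $p\in\mathbb H^n$ be proportional to $x-\sum_l\langle x,v_l\rangle v_l$. Then $p$ lies on all these walls, and
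$$\sinh^2d(x,p)=\sum_l\langle x,v_l\rangle^2\le n\sinh^2r\le\sinh^2(\sqrt n\,r).$$
Consider any other wall, with normal $v$. If its distance from $x$ exceeds $\sqrt n\,r$, then $x$ and $p$ lie on the same side of it. Otherwise (C1) makes $v$ orthogonal to every $v_l$, so $\langle p,v\rangle$ again has the sign of $\langle x,v\rangle$. Thus $p$ satisfies the defining conditions of every face that meets the ball. This proves the claim.

Take a path in $Y$ of length at most $r_0$, starting over $x$, and let $p$ be given by the claim with radius $r_0$. For each point of the path, the smallest cell containing it has a unique point over $p$. That point is locally constant along the path, so it is a single point $\tilde p$. The path therefore lies in the closed star of $\tilde p$. This star embeds in $\mathbb H^n$, because local injectivity makes lifts of segments from $p$ unique.

Suppose that the images of the endpoints are at distance $r$. Applying the claim with radius $r$ gives a common point of the two faces containing them. Since the star embeds, the endpoints are joined in $Y$ by a path of length at most $(2\sqrt n+1)r$.

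Now join any two points of $Y$ by a path whose length is within $1$ of their distance. By the preceding paragraph, its image is an $r_0$-local $(2\sqrt n+1,1)$-quasigeodesic. For large $r_0$, the local-to-global theorem makes it a $(C',C')$-quasigeodesic, where $C'$ depends only on $n$ (Coornaert, Delzant and Papadopoulos, 1990, Chapter 3). The Morse lemma gives quasiconvexity.

If the two points have the same image, the path has length at most $C'^2$. Taking $r_0\ge C'^2$, it lies in an embedded star, so the points coincide. ∎

### A.5 Proof of Proposition 4.2

Pass to a subsequence in which all $Z_i'$ cover the same component $Z'$ of $Z(W)$.

The fiber product $W\times_{\mathbb T^n}\mathbb H^n$ is a $\Gamma$-cover of $Z(W)$. It is a polyhedral complex whose cells are copies of faces, and its projection to $\mathbb H^n$ is locally injective. Let $Y$ be a component lying over $Z'$. Lemma 4.1, applied to the universal cover of $Y$, shows that $Y$ is simply connected and embeds as a quasiconvex set. Its stabilizer $H\cong\pi_1(Z')$ acts cocompactly on it. Hence $H$ is a quasiconvex subgroup of $\Gamma$.

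By (C3), there is a retraction $\rho:\Gamma_0\to H$ from a subgroup of finite index. Let $H_i=\pi_1(Z_i')\le H$, and put
$$\Gamma_i=\rho^{-1}(H_i),\qquad M_0=\Gamma_0\backslash\mathbb H^n,\qquad M_i=\Gamma_i\backslash\mathbb H^n .$$
Then $[\Gamma_0:\Gamma_i]=[H:H_i]\le D_i$. The group $H$ acts transitively on $\Gamma_0/\Gamma_i$ with stabilizer $H_i$. Thus $Z_i'$ is the pullback of $M_i$ along $Z'\to M_0$.

Replace $Z'\to M_0$ by a simplicial approximation, and let $f_i$ be its lift. The pullback description gives assertion 2. Since $\Gamma_i$ retracts onto $H_i$, assertion 1 follows. ∎

### A.6 Proof of Proposition 4.3

**A space of tori.** For a simplex $\sigma$ of $X$, let $\mathcal D_\sigma$ be the complex of cochains supported on simplices containing $\sigma$. By (A1), its only cohomology is $V_\sigma=H^d(\mathcal D_\sigma)$. Let $T_\sigma$ be the quotient of $V_\sigma$ by the lattice of integral classes.

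For $\tau\subset\sigma$, the inclusion $\mathcal D_\sigma\subset\mathcal D_\tau$ induces a homomorphism $T_\sigma\to T_\tau$. Glue the spaces $\sigma\times T_\sigma$ by these maps to obtain a space $\mathcal T\to X$.

With $\sigma$ ranging over the simplices of $\widetilde X$, there are equivariant chain maps
$$
C_*(\widetilde{\mathcal T})\xleftarrow{\ \simeq\ }\bigoplus_\sigma\sigma\otimes C_*(T_\sigma)\xrightarrow{\ I\ }\bigoplus_\sigma\sigma\otimes V_\sigma\xleftarrow{\ \simeq\ }\bigoplus_\sigma\sigma\otimes\mathcal D_\sigma\xrightarrow{\ J\ }C_c^{\,n-*}(\widetilde X).
$$
The sums are total complexes. The space $V_\sigma$ has degree one, and $j$-cochains in $\mathcal D_\sigma$ have degree $n-j$. From left to right, the maps are:

1. the cross product of singular chains;
2. the map $I$ sending a path in $T_\sigma$ to the displacement of its lift to $V_\sigma$, and sending simplices of other dimensions to zero;
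3. projection onto top cohomology;
4. the map $J$ given by augmentation in the first factor.

Filtering by $\dim\sigma$ shows that the two backward arrows are quasi-isomorphisms. All the complexes are bounded below and free over $\mathbb R[\pi]$, so these arrows have equivariant homotopy inverses. We obtain an equivariant chain map
$$\Lambda:C_*(\widetilde{\mathcal T})\to C_c^{\,n-*}(\widetilde X).$$

**A nonzero class.** Pass to $\pi$-coinvariants. We claim that $\Lambda:H_n(\mathcal T)\to H^0(X)$ is onto.

First, the tensor $\sum_\sigma\pm\,\sigma\otimes\sigma^*$ representing the identity of $C_*(X)$ is a cycle of degree $n$. The map $J$ sends it to the constant cochain $1$.

Second, the skeletal spectral sequence of $\mathcal T$ has $E^1_{s,t}=\bigoplus_{\dim\sigma=s}H_t(T_\sigma)$. Multiplication by $2$ on all the tori acts on row $t$ by $2^t$, so the sequence degenerates at $E^2$. The map $I$ is an isomorphism on row one, which is the only row of its target. Hence $I$ is onto in homology, and the claim follows.

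**A manifold.** By Serre (1953), framed bordism and homology agree rationally. There is therefore a closed, connected, stably parallelizable $n$-manifold $N$ and a map $g:N\to\mathcal T$ with $\Lambda g_*[N]\ne0$. Triangulate $N$. The composition
$$
C_c^*(\widetilde N)\xrightarrow{\ \cap[\widetilde N]\ }C_{n-*}(\widetilde N)\xrightarrow{\ \Lambda g_*\ }C_c^*(\widetilde X)
$$
is an equivariant cochain map between finitely generated free complexes. On the quotients it sends $1$ to a nonzero constant. After rescaling, its transpose is an equivariant, augmentation-preserving chain map $C_*(\widetilde X)\to C_*(\widetilde N)$. The image lies over the $(n-1)$-skeleton of $N$.

**An immersion.** Remove from $N$ a point outside that skeleton. The remaining manifold is stably parallelizable and has homotopy dimension less than $n$, so it is parallelizable. Being open, it immerses in $\mathbb R^n$ (Hirsch, 1961).

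Pull back a sufficiently fine cubical grid, and let $W$ be the union of the lifted cubes that meet the skeleton. Rescaling the grid gives a cubical immersion $W\to\mathbb T^n$. A cellular approximation to the inclusion of the skeleton in $W$ gives the required chain map. ∎

### A.7 Proof of Theorem 5.1

**Transporting expansion.** Take $d=n-1$, and take $W$ from Proposition 4.3. Let $Z_i\to Z(W)$ be the pullback of $X_i\to X$. Composing the chain map of that proposition with (2) gives chain maps $C_*(X_i)\to C_*(Z_i)$ with augmentation $e$. They all descend from one equivariant map. Hence each simplex of $Z_i$ occurs in the images of boundedly many simplices of $X_i$.

Since $X_i$ is connected, projection to some component $Z_i'$ has constant nonzero augmentation on vertices. Apply Proposition 4.2, subdivide, compose with $f_i$, and transpose. We obtain cochain maps $C^*(M_i)\to C^*(X_i)$ that enlarge supports by a bounded factor and send $1$ to a nonzero constant.

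Poincaré duality on the universal cover of $M_0$ has an equivariant homotopy inverse. Descending it to $M_i$ and composing gives chain maps
$$
\lambda_i:C_{n-*}(M_i)\to C^*(X_i),\qquad |\lambda_i(P)|\le C|P|,\qquad \lambda_i[M_i]\ne0. \tag{3}
$$

**Deforming the fibers.** Let $F:M_i\to\mathbb R^q$ be continuous, and put $A=\sup_y\|F^{-1}(y)\|_{n-q}$. An open cover of a fiber also covers all nearby fibers. By compactness, there is a grid $Q\supset F(M_i)$ such that
$$\|F^{-1}(B(y,4\varepsilon))\|_{n-q}\le A+1\qquad\text{for all }y\in Q .$$

Choose a singular fundamental cycle $\zeta$ of $M_i$ whose simplices have $F$-images of diameter less than $\varepsilon$. For a $j$-cell $t$ of $Q$, put
$$\Sigma(t)=\pm\,\zeta\cap F^*\mathsf a^*t .$$
Then $\partial\Sigma=\Sigma\delta$ and $\Sigma(1)=\zeta$. By (1), $\|\Sigma(t)\|_{n-j}\le A+1$.

For $j=q,q-1,\dots,0$, we construct linear maps $P$ and $R$, with $P(t)$ simplicial, such that
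$$\Sigma(t)-R(\delta t)=P(t)+\partial R(t).\tag{4}$$
By the preceding stage, the left side has simplicial boundary $P(\delta t)$. Lemma 2.2 therefore applies, with $k=n-j\ge1$. There are $q+1$ stages, and $\delta t$ has at most $2q$ terms. Hence
$$|P(t)|+\|R(t)\|_{n-j+1}\le C(A+1).$$

Equation (4) gives $\partial P=P\delta$ and $P(1)=[M_i]$. By (3), Lemma 2.1 applies to $G=\lambda_iP$, and yields
$$\kappa D_i\le C(A+1).$$
Since $\operatorname{Vol}(M_i)\le D_i\operatorname{Vol}(M_0)$, this proves the bound for all large $i$. Finally, $w_q(M_i)\le\|M_i\|_{n-q}\le C\operatorname{Vol}(M_i)$, so the volumes tend to infinity. ∎

### A.8 Proof of Theorem 5.2

Take $d=q$ and put $b=2q+1$. We use the following theorem of Ostrand (1965). A compact metric space of dimension at most $q$ has arbitrarily fine finite open covers, colored with $b$ colors, such that sets of the same color have disjoint closures and every point lies in sets of at least $q+1$ colors. We call these *Ostrand covers*.

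**The complex.** Since $n-b\ge2q+1$, we can embed $X$ in $\mathbb R^{n-b}$. Fix an open neighborhood that retracts onto $X$. Take a fine Ostrand cover of $X$, and thicken its members slightly to open subsets $O$ of $\mathbb R^{n-b}$, called *patches*.

Using a fine cubical grid, rescaled to unit size, choose finite cube complexes $K_O$ and $U$ as follows.

- We have $\overline O\subset\operatorname{int}K_O$, and $K_O$ lies in a ball within the retracting neighborhood.
- Complexes $K_O$ of the same color are disjoint.
- We have $X\subset U$, and every point of $U$ lies in patches of at least $q+1$ colors.

Write $O^j$ and $K^j$ for the unions of the sets of color $j$. Let $T=(\mathbb R/2\mathbb Z)^b$, and define
$$
W=\{(x,z)\in U\times T:\ \text{for every }j,\ x\in K^j\text{ or }z_j\in[0,1]\}.
$$
Both $W$ and $U\times T$ immerse cubically in $\mathbb T^n$. Pull back $X_i\to X$ along the retraction to get covers $Z_i\subset Z_i^+$ of $Z(W)\subset Z(U\times T)$. We will prove that
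$$b_q(Z_i)\ge cD_i.\tag{5}$$

Index the lifted patches by $v$, writing $O_v\subset K_v$. A cellular approximation to $X\hookrightarrow U$ lifts to a chain map $\gamma$ from $X_i$ to the corresponding cover of $U$. For some constant $\Delta$, each $K_v$ meets at most $\Delta$ of the sets $K_w$, and meets the support of $\gamma(\sigma)$ for at most $\Delta$ simplices $\sigma$.

**Local cohomology classes.** Let $\alpha_j\in H^1(Z_i^+)$ be the pullback of the generator of the $j$th circle. Put $Z_v=Z_i\cap\{x\in O_v\}$.

For $v$ of color $j$, define a map from $Z_i$ to the circle $(\mathbb R/2\mathbb Z)/[0,1]$. It equals $z_j$ over $K_v$, and equals the collapsed point elsewhere. The definition of $W$ makes it continuous. Its class $\beta_v\in H^1(Z_i)$ satisfies
$$
\beta_v|_{Z_v}=\alpha_j|_{Z_v},\qquad \beta_v|_{Z_w}=0\quad\text{if }K_v\cap K_w=\varnothing. \tag{6}
$$

Let $F:Z_i\to\mathbb R^q$ be a map for which restriction of $H^1(Z_i)$ to every fiber has rank at most $k$. By continuity of Čech cohomology and compactness, there is a grid $Q\supset F(Z_i)$ such that the same rank bound holds on every set $F^{-1}(B(y,4\varepsilon))$.

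Any collection of the sets $K_v$ has a pairwise disjoint subcollection containing at least a fraction $1/\Delta$ of them. By (6), the classes $\beta_v$ of such a subcollection are linearly independent on $F^{-1}(B(y,4\varepsilon))$ if each is nonzero on its own part of that set. Therefore
$$
\#\{v:\ \beta_v\ne0\text{ on }Z_v\cap F^{-1}(B(y,4\varepsilon))\}\le\Delta k. \tag{7}
$$

**Localizing the cup product.** Take an Ostrand cover of $Q$ by sets $V$ of diameter less than $\varepsilon$. Let $Z_i^\circ$ be the interior of $Z_i$ in $Z_i^+$. For $v$ and $V$ of the same color, put
$$E_{v,V}=Z_i^\circ\cap Z_v\cap F^{-1}(V).$$
Call this open set *active* if $\beta_v$ is nonzero on it. Also put
$$A_j=\{x\notin\overline{O^j},\ z_j\ne1/2\}\subset Z_i^+ .$$

These open sets cover $Z_i^+$. Indeed, a point outside every $A_j$ has, for each $j$, either $x\in\operatorname{int}K^j$ or $z_j=1/2$. It therefore lies in $Z_i^\circ$. Its coordinate $x$ and its image under $F$ are each covered by at least $q+1$ of the $2q+1$ colors, so they share a color.

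For fixed $j$, the set $A_j$ and the inactive sets of color $j$ are pairwise disjoint, and $\alpha_j$ vanishes on each of them. Hence $\alpha_j$ vanishes on their union $\Omega_j$. The relative cup product shows that $\alpha_1\cdots\alpha_b$ has a representative cocycle $\omega$ that vanishes on all singular simplices in $\Omega=\bigcup_j\Omega_j$.

Consider the chain map
$$S:C_*(X_i)\to C_{*+b}(Z_i^+),\qquad S(\sigma)=\mathsf t\big(\gamma(\sigma)\times[T]\big).$$
After repeated barycentric subdivision, each simplex of each $S(\sigma)$ lies in $\Omega$ or in one active set. Put
$$s(\sigma)=\pm\,S(\sigma)\cap\omega .$$
This is a chain map. Every simplex of $s(\sigma)$ lies in an active set $E_{v,V}\subset Z_i$ for which $K_v$ meets the support of $\gamma(\sigma)$. If $\sigma$ is a vertex, then $S(\sigma)$ is a cycle mapping to $T$ with degree $e$. Thus $s(\sigma)$ has augmentation $\pm e$.

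**Conclusion.** Let $G:C^*(Q)\to C^*(X_i)$ be the transpose of $\mathsf aF_*s$. Then $G(1)\ne0$.

Fix a cell $t$ and a point $y\in t$. If $\sigma$ belongs to the support of $G(t)$, then (1) gives an active set $E_{v,V}$ with $V\subset B(y,4\varepsilon)$ and with $K_v$ meeting the support of $\gamma(\sigma)$. By (7) there are at most $\Delta k$ such $v$, and each accounts for at most $\Delta$ simplices $\sigma$. Hence $|G(t)|\le\Delta^2k$. Lemma 2.1 gives $k\ge\kappa D_i/\Delta^2$, which proves (5).

Different components of $Z_i$ can be mapped to disjoint regions of $\mathbb R^q$. Therefore some component $Z_i'$ satisfies $b_q(Z_i')\ge cD_i$. Apply Proposition 4.2 to these components.

For any continuous $F:M_i\to\mathbb R^q$, the map $f_i$ sends each fiber of $F\circ f_i$ into the corresponding fiber of $F$. Since $f_i^*$ is onto in degree one,
$$b_q(M_i)\ge b_q(Z_i')\ge cD_i\ge c\,\frac{\operatorname{Vol}(M_i)}{\operatorname{Vol}(M_0)} .$$
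Finally, $b_q(M_i)\le\dim H^1(M_i)\le C\operatorname{Vol}(M_i)$, so the volumes tend to infinity. ∎
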